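# Spencer's conjecture and Cartan's realization problem for smooth elliptic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spencer's conjecture asserts that a formally integrable elliptic system with $C^\infty$ coefficients is locally solvable whenever its compatibility conditions hold, and more generally that its Spencer complex is locally exact. We prove that the conjecture is true in dimension at most three and false in every dimension at least four. More precisely, consider systems in $n$ variables whose complex characteristic cone has dimension $\kappa$. Exactness in degree $q\ge1$ holds for all of them if and only if $q\ge\min(\kappa,\lfloor n/2\rfloor)$. We also prove smooth versions of the Cartan–Kähler theorem and of Cartan's realization theorem for elliptic involutive systems with $n\le3$ or $\kappa\le1$, and show that both fail for every other pair $(n,\kappa)$.

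## 1. Introduction

Fernandes and Struchiner [5] showed that a smooth Cartan realization problem of finite type is solvable exactly when its data satisfy the identities forced by $d^2=0$, that is, when they define a Lie algebroid. Most classification problems in geometry are of infinite type. For these, the general existence theorem requires analytic data (Cartan; see Bryant [1] and Fernandes–Smilde [4]). Lewy's example [12] shows that some further hypothesis is needed for smooth data. Since the Newlander–Nirenberg theorem [15], the expected hypothesis has been ellipticity.

Let $R$ be a formally integrable linear system with smooth coefficients, and let $H^q(R)$ be the cohomology sheaves of its Spencer complex (see §2). The vanishing of $H^1(R)$ means that the inhomogeneous system is locally solvable for every smooth right-hand side satisfying the compatibility conditions.

**Spencer's conjecture** [19]. *If $R$ is elliptic, then $H^q(R)=0$ for all $q\ge1$.*

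The main known cases are the following:

- analytic coefficients [19];
- constant coefficients (Ehrenpreis, Malgrange, Palamodov; see [16]);
- symbols satisfying the $\delta$-estimate (MacKichan [13]);
- complexes with a coercive Neumann problem (Sweeney [20]).

Smooth existence is also known for elliptic systems in two variables (Kakié [10]) and for structures modelled on elliptic analytic Lie equations (Malgrange [14]). The conjecture is recorded as open in [11], and we know of no later solution.

### The linear theorem

Let $\kappa$ be the complex dimension of the characteristic cone in $\mathbb C^n$, origin included. In Cartan's language, the general solution depends on functions of $\kappa$ variables. Finite type means $\kappa=0$, and ellipticity forces $\kappa<n$.

**Theorem A.** *Let $q\ge1$ and $0\le\kappa<n$.*

1. *If $q\ge\min(\kappa,\lfloor n/2\rfloor)$, then $H^q(R)=0$ for every smooth, formally integrable, elliptic system $R$ in $n$ variables whose characteristic cone has dimension $\kappa$.*
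2. *If $q<\min(\kappa,\lfloor n/2\rfloor)$, there is such a system on $\mathbb R^n$, with constant principal symbol, for which the stalk $H^q(R)_0$ is infinite dimensional.*

The basic counterexample consists of two commuting scalar equations on $\mathbb C^2$:
$$
\partial_{\bar z}u=0,\qquad \partial_{\bar w}^{21}u+A\,(z\partial_z u)=f. \tag{1.1}
$$
Here $A$ is a differential operator of order at most $19$ in the $w$-plane with smooth coefficients, and $f$ is smooth. The only compatibility condition, $\partial_{\bar z}f=0$, holds. Yet (1.1) has no solution near the origin. We have not tried to minimize the order.

### The nonlinear theorems

Write $T^*=(\mathbb R^n)^*$. A *tableau* is a subspace $\mathfrak g\subset T^*\otimes V$, where $V$ is a finite-dimensional vector space. Its characteristic cone is
$$\{\zeta\in\mathbb C^n:\ \zeta\otimes v\in\mathfrak g_{\mathbb C}\text{ for some }v\ne0\}.$$
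We again call its dimension $\kappa$. The tableau is *elliptic* if the cone has no nonzero real point.

A first order system is a submanifold $\mathcal R$ of the jet space $J^1(\mathbb R^n,V)=\{(x,u,p)\}$ on which $(x,u)$ is a submersion. Its tableau at $y\in\mathcal R$ is $\mathfrak g_y=T_y\mathcal R\cap(T^*\otimes V)$. The system is *involutive* if:

- the tableaux are involutive and their first prolongations have constant dimension;
- every $y\in\mathcal R$ is the 1-jet of a map $u$ with $j^1u$ tangent to $\mathcal R$ at $y$.

**Theorem B (smooth Cartan–Kähler theorem).** *Let $\mathcal R$ be a smooth involutive system with elliptic tableaux. If $n\le3$ or $\kappa\le1$, every point of $\mathcal R$ is the 1-jet of a smooth local solution. For every $n\ge4$ and $2\le\kappa<n$, this statement is false.*

A *Cartan realization problem* consists of an open set $X\subset\mathbb R^d$, smooth functions $c^i_{jk}=-c^i_{kj}$ on $X$, and a submanifold $N\subset X\times(\mathbb R^d)^n$ whose projection to $X$ is a submersion. A *realization* is an $n$-manifold with a coframe $\theta$ and a map $(a,F)$ to $N$ such that
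$$
d\theta^i=-\tfrac12c^i_{jk}(a)\,\theta^j\wedge\theta^k,\qquad da=F_i\,\theta^i. \tag{1.2}
$$
The tableaux of the problem are the tangent spaces to the fibres of $N\to X$. The problem is *involutive* if the following hold at each $(a,F)\in N$.

- **(C1)** The cyclic sum over $j,k,l$ of $F_j^\mu\partial_\mu c^i_{kl}+c^i_{jm}c^m_{kl}$ vanishes.
- **(C2)** There are $F_{ij}\in\mathbb R^d$ with $F_{ij}-F_{ji}=c^k_{ij}F_k$ such that each vector $(F_i;F_{i1},\dots,F_{in})$ is tangent to $N$.
- **(C3)** The tableau is involutive, and the dimension of its first prolongation does not depend on the point.

When $N$ is a graph over $X$, these are the Lie algebroid identities of [5].

**Theorem C (smooth realization theorem).** *A smooth involutive realization problem with elliptic tableaux has a smooth realization through every point of $N$, provided $n\le3$ or $\kappa\le1$. For every $n\ge4$ and $2\le\kappa<n$, this statement is false.*

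Our counterexamples fail at particular points. We do not know whether failure can occur at every point of an open set.

### Method and standard tools

In (1.1), the $k$-th Taylor coefficient in $z$ satisfies an equation with operator $\partial_{\bar w}^{21}+kA$. Each of these operators is locally solvable. A failure of unique continuation lets us arrange that they are not all solvable on any common disc.

For the positive results we construct a convex domain, an iterated double cone, on which the frozen complex can be solved with the gain of one full derivative. This property is stable under perturbation.

Besides the formal theory recalled in §2, we use the following standard facts. Fix $0<\alpha<1$.

- **Schauder theory.** We use local solvability and interior regularity for determined elliptic systems. Also, convolution with a kernel on $\mathbb R^n$ that is homogeneous of degree $1-n$ and smooth off $0$ maps $C^{k,\alpha}_c$ to $C^{k+1,\alpha}_{\rm loc}$.
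- **The Ehrenpreis–Malgrange–Palamodov theorem** ([16]; see also [9, §7.6]). A complex of homogeneous constant coefficient operators that is exact on polynomials in positive degrees is exact in those degrees on smooth functions on any convex open set.

## 2. Algebraic preliminaries

A *symbol complex* on $\mathbb R^n$ is a finite-dimensional graded complex vector space $E=\bigoplus_{j\ge0}E^j$, with linear maps $e_1,\dots,e_n$ of degree one, such that $e(\zeta)=\sum\zeta_ie_i$ has square zero for all $\zeta$. Real complexes are complexified, and real solutions are recovered by taking real parts. Put $D=\sum e_i\partial_i$, $S=\mathbb C[\zeta_1,\dots,\zeta_n]$, and
$$
\Sigma_j=\{\zeta\in\mathbb C^n:\ H^i(E,e(\zeta))\ne0\text{ for some }i\ge j\}.
$$
This is an algebraic cone. It is empty exactly when $E^i=0$ for all $i\ge j$. We set $\dim\emptyset=-\infty$.

Call $E$ *elliptic* if $\Sigma_0\cap\mathbb R^n\subset\{0\}$. Call it *polynomially exact* if $D$ is exact in positive degrees on $E$-valued polynomials.

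**Lemma 2.1.** *If $E$ is polynomially exact, then $\dim\Sigma_j\le n-j$, and $\Sigma_0$ is the set where $e(\zeta)|_{E^0}$ is not injective.*

*Proof.* By graded duality, $S\otimes(E^\bullet)^*$ is a free resolution of an $S$-module $\mathcal N$. The space $H^i(E,e(\zeta))$ is dual to $\operatorname{Tor}_i(\mathcal N,\mathbb C_\zeta)$. Hence $\Sigma_0=\operatorname{supp}\mathcal N$, which is the second claim.

At the generic point $\mathfrak p$ of a component of $\Sigma_j$, we have $\operatorname{Tor}_i(\mathcal N_{\mathfrak p},k(\mathfrak p))\neq0$ for some $i\ge j$. The regular local ring $S_{\mathfrak p}$ therefore has dimension at least $j$. ∎

For any symbol complex, let $I_j$ be the set of $P\in S$ such that
$$
P(\zeta)\,\mathrm{id}=e(\zeta)h_P(\zeta)+h_P(\zeta)e(\zeta)\quad\text{on }E^j \tag{2.1}
$$
for some polynomial family of maps $h_P(\zeta):E^\bullet\to E^{\bullet-1}$. This is a homogeneous ideal. If $P$ is homogeneous, we can take $h_P$ homogeneous in $\zeta$ of degree $\deg P-1$.

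**Lemma 2.2.** *The zero set of $I_j$ is contained in $\Sigma_j$.*

*Proof.* Let $\zeta_0\notin\Sigma_j$. Choose a constant $h:E^\bullet\to E^{\bullet-1}$ such that $U(\zeta)=e(\zeta)h+he(\zeta)$ is the identity on $E^j$ at $\zeta_0$. Put $P=\det(U|_{E^j})$, so that $P(\zeta_0)=1$. By Cayley–Hamilton, $P\,\mathrm{id}=U\,c(U)$ on $E^j$ for a polynomial $c$ with coefficients in $S$. Since $U$ commutes with $e$, (2.1) holds with $h_P=h\,c(U)$. ∎

Let $\mathfrak g\subset T^*\otimes V$ be a tableau. Put $\mathfrak g^0=V$. For $l\ge1$, let $\mathfrak g^l$ be the space of $V$-valued homogeneous polynomials of degree $l$ in $y\in\mathbb R^n$ whose derivatives of order $l-1$ lie in $\mathfrak g$. Let $\delta=\sum dx_i\wedge\partial/\partial y_i$. By Serre's criterion [2, Ch. VIII], $\mathfrak g$ is involutive exactly when $\delta$ is exact at $\Lambda^jT^*\otimes\mathfrak g^l$ for all $j$ and all $l\ge1$. Define a symbol complex by
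$$
C^j(\mathfrak g)=(\Lambda^jT^*\otimes V)/\delta(\Lambda^{j-1}T^*\otimes\mathfrak g),\qquad e(\zeta)=\zeta\wedge{}.
$$
The next lemma is classical [18].

**Lemma 2.3.** *If $\mathfrak g$ is involutive, then $C(\mathfrak g)$ is polynomially exact and $\Sigma_0$ is the characteristic cone of $\mathfrak g$. Consequently*
$$
\dim\Sigma_{q+1}\le q\qquad\text{whenever }q\ge\min(\kappa,\lfloor n/2\rfloor). \tag{2.2}
$$

*Proof.* Consider polynomials in $x$ with values in $\Lambda T^*\otimes\bigoplus_l\mathfrak g^l$, with differential $d-\delta$. The substitution $y\mapsto y+x$ conjugates this differential to $d$, so the complex is exact in positive degrees.

This complex maps onto the complex of $C(\mathfrak g)$-valued polynomials. The kernel is $\delta$-acyclic by involutivity. It is therefore $(d-\delta)$-acyclic, by induction on the degree in $x$. This proves polynomial exactness.

Lemma 2.1 now identifies $\Sigma_0$ and gives $\dim\Sigma_{q+1}\le\min(\kappa,n-q-1)$, which implies (2.2). ∎

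We recall the formal theory of linear systems [6, 18, 19], [2, Ch. IX–X]. A system $R=R_k$ is a subbundle of the bundle of $k$-jets of a vector bundle. It is *formally integrable* if its prolongations $R_l$ are subbundles and all the maps $R_{l+1}\to R_l$ are onto.

For large $l$, the tableaux $\mathfrak g_x=\ker(R_{l+1}\to R_l)_x\subset T^*\otimes (R_l)_x$ are involutive and have the same characteristic cone as $R$. The spaces $C^j(\mathfrak g_x)$ then form vector bundles. The *Spencer complex* is a complex of first order operators $\mathsf D$ on these bundles, with principal symbol $\zeta\wedge{}$.

Its cohomology sheaves $H^q(R)$ do not depend on the large integer $l$. They agree with those of any formally exact compatibility complex of $R$. Indeed, let $\mathcal D$ be the ring of differential operators with smooth coefficients. All these complexes are obtained by applying $\operatorname{Hom}_{\mathcal D}(-,C^\infty)$ to locally free resolutions of the same $\mathcal D$-module $\bigcup_lR_l^*$.

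## 3. The counterexamples

Elliptic equations with compactly supported solutions were first constructed by Pliś [17]. We need one in the plane with constant principal part. We use the mode-gluing method of Pliś and Cohen (see [8, §13.6]).

**Proposition 3.1.** *There are a nonzero $v\in C_c^\infty(\mathbb C)$ and an operator $B$ of order at most $19$, with coefficients in $C_c^\infty(\mathbb C)$, such that $\partial_{\bar w}^{21}v=Bv$.*

We work first on the cylinder $\mathbb R_t\times(\mathbb R/2\pi\mathbb Z)_\vartheta$, with $\Lambda=-i\partial_\vartheta$ and $Z=\partial_t-\Lambda$. Wherever $(v,\Lambda v)\ne(0,0)$, any function $h$ can be written as
$$
h=B_hv,\qquad B_h=\frac{h}{|v|^2+|\Lambda v|^2}\big(\bar v+\overline{\Lambda v}\,\Lambda\big). \tag{3.1}
$$

**Lemma 3.2.** *Let $p$ be a polynomial of degree at most $21$. There are a smooth function $v$ on the cylinder and a smooth operator $B$ of order at most $19$ such that $p(Z)v=Bv$ and:*

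- *$v=0$ for $t\le0$;*
- *$(v,\Lambda v)\ne(0,0)$ for $t>0$;*
- *$v=y(t)e^{i\lambda\vartheta}$ for $t\ge1$, with $\lambda$ a positive integer.*

*Proof.* Put
$$\mathcal M=\Lambda^{18}\big(t^2(\partial_t+\Lambda)-1\big)-p(Z).$$
For $j\ge j_0$, where $j_0$ is large, set
$$
t_j=j^{-3},\qquad \lambda_j=\lfloor j^6/2\rfloor,\qquad \phi_j=c_j\exp(-1/t-\lambda_jt+i\lambda_j\vartheta).
$$
The constants $c_j>0$ are chosen in Step 2. For a function $a(t)$,
$$
\big(t^2(\partial_t+\Lambda)-1\big)(\phi_ja)=\phi_j\,t^2a',\qquad Z(\phi_ja)=\phi_j\,(\partial_t+t^{-2}-2\lambda_j)a.
$$

*Step 1: approximate solutions.* Use the variable $s=j^4(t-t_j)\in[-4,4]$, whose range covers $[t_{j+1},t_{j-1}]$. Since $t=j^{-3}(1+s/j)$, the functions $j^{-5}(t^{-2}-2\lambda_j)$ are bounded in $C^\infty[-4,4]$. So $p(Z)$ acts on $a$ as $j^{105}$ times an operator in $s$ whose coefficients are bounded in $C^\infty$.

On the other hand, $\lambda_j^{18}t^2\partial_t=j^{106}m_j(s)\partial_s$, where $m_j\to2^{-18}$ in $C^\infty$. Hence
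$$
\mathcal M(\phi_ja)=j^{106}m_j\phi_j\,(\partial_s-j^{-1}N_j)a,
$$
where $N_j$ has order at most $21$ and coefficients bounded in $C^\infty[-4,4]$.

Define $a_{j,0}=1$ and $a_{j,r+1}=\int_0^sN_ja_{j,r}$. The numbers
$$C_l=\sup_j\max_{r\le l}\|a_{j,r}\|_{C^l}$$
are finite. Choose $r_j\to\infty$ so slowly that $C_{r_j+1}\le j^{1/2}$ for large $j$, and put $a_j=\sum_{r\le r_j}j^{-r}a_{j,r}$. Then $a_j\to1$ in $C^\infty$. Moreover
$$
(\partial_s-j^{-1}N_j)a_j=-j^{-r_j-1}\partial_sa_{j,r_j+1},
$$
which is $O(j^{-L})$ in $C^\infty$ for every $L$. Increase $j_0$ so that $|a_j|\ge1/2$.

*Step 2: gluing.* Let $J_j=[t_{j+1},t_j]$. Choose the $c_j$ successively so that $|\phi_j|=|\phi_{j+1}|$ at the midpoint of $J_j$. We have $\lambda_{j+1}-\lambda_j\sim3j^5$ and $|J_j|\sim3j^{-4}$. Therefore $|\phi_{j+1}/\phi_j|$ is at most $e^{-j}$ on the upper quarter of $J_j$, and at least $e^j$ on the lower quarter.

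Choose $\chi_j\in C_c^\infty(t_{j+1},t_{j-1})$ with $|\chi_j^{(r)}|\le C'_rj^{4r}$, equal to $1$ on the upper three quarters of $J_j$ and on the lower three quarters of $J_{j-1}$. Set
$$
v=\sum_{j\ge j_0}\chi_j\phi_ja_j\qquad(0<t\le t_{j_0}).
$$
On $J_j$ only the terms $j$ and $j+1$ occur. Put $\rho=\max(|\phi_j|,|\phi_{j+1}|)$ there. For every multi-index $\beta$ and every $L$, we have on $J_j$
$$
|\partial^\beta v|\le j^{C_\beta}\rho,\qquad
|\partial^\beta\mathcal Mv|\le C_{\beta,L}\,j^{-L}\rho,\qquad
|v|+|\Lambda v|\ge j^{-C}\rho. \tag{3.2}
$$
The first bound is immediate. The second follows from Step 1, because a cutoff is differentiated only where its mode $\phi_j$ or $\phi_{j+1}$ has modulus at most $e^{-j}\rho$. For the third, apply $\Lambda-\lambda_j$ or $\Lambda-\lambda_{j+1}$ to isolate the larger mode, whose cutoff equals $1$.

*Step 3: conclusion.* The function $\rho$ is continuous and piecewise smooth. On $J_j$,
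$$(\log\rho)'\ge t^{-2}-\lambda_{j+1}\ge\tfrac13t^{-2}.$$
Thus $\rho\le Ce^{-1/(3t)}$. By (3.2), both $v$ and the coefficients of $B_{\mathcal Mv}$ extend smoothly by zero to $t\le0$.

Near $t_{j_0}$ we have $v=y(t)e^{i\lambda_{j_0}\vartheta}$ with $y\ne0$. Continue $v$ in this form to all larger $t$, keeping $y\neq0$. The operator $B=\Lambda^{18}(t^2(\partial_t+\Lambda)-1)-B_{\mathcal Mv}$ then has the required properties. ∎

*Proof of Proposition 3.1.* With $w=e^{t+i\vartheta}$ we have $Z=2\bar w\partial_{\bar w}$, and
$$p(Z):=\prod_{r=0}^{20}(Z-2r)=(2\bar w)^{21}\partial_{\bar w}^{21}.$$
Let $(v_+,B_+)$ be given by Lemma 3.2 for $p$. Apply the lemma also to $p(-Z)$, and pull back by $(t,\vartheta)\mapsto(4-t,-\vartheta)$. This gives $(v_-,B_-)$ with $p(Z)v_-=B_-v_-$ and $v_-=0$ for $t\ge4$.

Take a smooth $\eta(t)$ equal to $1$ for $t\le1$ and to $0$ for $t\ge3$. Put
$$v=\eta v_++(1-\eta)v_-,\qquad B'=\eta B_++(1-\eta)B_-.$$
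Then $v$ is supported in $0\le t\le4$, and $h=(p(Z)-B')v$ is supported in $1\le t\le3$. In the latter region $v_\pm$ are nowhere vanishing single modes with frequencies of opposite sign, so $(v,\Lambda v)\ne(0,0)$. By (3.1), $p(Z)v=(B'+B_h)v$.

Finally, divide by $(2\bar w)^{21}$ and multiply the coefficients on the right-hand side by a cutoff in $C_c^\infty(\mathbb C\setminus0)$ equal to $1$ near $\operatorname{supp}v$. ∎

### Proof of Theorem A(2)

The hypothesis says that $n\ge2q+2$ and $\kappa\ge q+1$.

*The operators.* Choose disjoint closed discs $\Delta_\nu\subset\mathbb C\setminus0$ converging to $0$. Translating and rescaling Proposition 3.1 gives $v_\nu\ne0$ and $B_\nu$, both supported in $\Delta_\nu$, with $\partial_{\bar w}^{21}v_\nu=B_\nu v_\nu$.

Let $B_\nu^{\mathsf t}$ be the formal transpose. Choose positive integers $k_1<k_2<\cdots$ such that the coefficients of $k_\nu^{-1}B_\nu^{\mathsf t}$ have $C^\nu$ norm at most $2^{-\nu}$. Then $A=\sum_\nu k_\nu^{-1}B_\nu^{\mathsf t}$ is a smooth operator of order at most $19$, and
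$$
(\partial_{\bar w}^{21}+k_\nu A)^{\mathsf t}v_\nu=-\partial_{\bar w}^{21}v_\nu+B_\nu v_\nu=0. \tag{3.3}
$$

Write $\mathbb R^n=\mathbb C^q_w\times\mathbb C_z\times\mathbb R_y^{n-2q-2}$, and let $A_i$ be $A$ acting in the variable $w_i$. Define
$$
L_i=\partial_{\bar w_i}^{21}+A_i\,z\partial_z\qquad(1\le i\le q).
$$
Let $L_{q+1},\dots,L_m$ be $\partial_{\bar z}$ and the derivatives $\partial/\partial y_r$. These $m$ operators commute. Their principal symbols are powers of independent constant linear forms, so they form a regular sequence. The common zero set of the symbols has dimension $q+1$ and contains no nonzero real point.

*Formal integrability.* Let $M=\mathcal D/\sum\mathcal DL_i$, with the order filtration $M_l$. Filter the Koszul complex of right multiplication by the $L_i$ on $\mathcal D$, giving the $i$-th generator the weight $\operatorname{ord}L_i$. The associated graded complex is the Koszul complex of the symbols, which is a resolution.

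It follows that the $l$-th filtered piece is a resolution of $M_l$ by free $C^\infty$-modules, and that $M_l/M_{l-1}$ is free. So the system $L_1u=\dots=L_mu=0$, prolonged to order $21$, is a formally integrable elliptic system $R$ with $R_l=M_l^*$. Its formally exact compatibility complex is
$$
\Big(C^\infty\otimes\Lambda^\bullet\mathbb C^m,\ \ \sum_i\omega_i\wedge L_i\Big), \tag{3.4}
$$
where $\omega_1,\dots,\omega_m$ is a basis of $\mathbb C^m$. Thus (3.4) computes $H^\bullet(R)$.

*The obstruction.* Let
$$
f=\sum_\nu\varepsilon_\nu\,z^{k_\nu}\prod_{i=1}^q\overline{v_\nu(w_i)},
$$
where the constants $\varepsilon_\nu$ decrease fast enough for convergence in $C^\infty(\mathbb R^n)$, and infinitely many of them are nonzero. Since $L_if=0$ for $i>q$, the form $f\,\omega_1\wedge\dots\wedge\omega_q$ is closed in (3.4).

Suppose it is exact near $0$. Then $f=\sum_{i\le q}L_iu_i$ near $0$, for some smooth functions $u_i$. Every smooth $u$ satisfies
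$$\partial_z^k(z\partial_zu)|_{z=0}=k\,\partial_z^ku|_{z=0}.$$
Apply $\partial_z^{k_\nu}/k_\nu!$ to the equation and set $z=0$, $y=0$. We obtain smooth functions $u_{i,\nu}$ with
$$
\varepsilon_\nu\prod_i\overline{v_\nu(w_i)}=\sum_{i}(\partial_{\bar w_i}^{21}+k_\nu A_i)\,u_{i,\nu}
$$
on a neighbourhood of $0\in\mathbb C^q$ that does not depend on $\nu$.

For large $\nu$ this neighbourhood contains $\Delta_\nu^q$. Multiply by $\prod_iv_\nu(w_i)$ and integrate. By (3.3), $\varepsilon_\nu\|v_\nu\|_{L^2}^{2q}=0$ for all large $\nu$, a contradiction.

Sequences $(\varepsilon_\nu)$ with pairwise disjoint infinite supports give linearly independent classes. So $H^q(R)_0$ is infinite dimensional.

This settles the case $\kappa=q+1$. For larger $\kappa<n$, take the direct sum with the constant coefficient elliptic system
$$(\partial_1^2+\dots+\partial_{\kappa+1}^2)u'=0,\qquad \partial_iu'=0\quad(i>\kappa+1),$$
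whose characteristic cone has dimension $\kappa$. ∎

## 4. Solving the frozen complex without loss of derivatives

**Theorem 4.1.** *Let $E$ be an elliptic, polynomially exact symbol complex, and let $q\ge1$ satisfy $\dim\Sigma_{q+1}\le q$. Then there is a bounded convex open set $\Omega\ni0$ with the following property. Write $\|\cdot\|_k$ for the norm of $C^{k,\alpha}(\overline\Omega)$. For every $j\ge q$ and every $f\in C^{3,\alpha}(\overline\Omega,E^j)$, there is $v\in C^{4,\alpha}(\overline\Omega,E^{j-1})$ with*
$$
\|v\|_4\le C\|f\|_3,\qquad \|f-Dv\|_3\le C\|Df\|_2, \tag{4.1}
$$
*where $C$ does not depend on $f$.*

The proof extends closed sections from $\Omega$ to $\mathbb R^n$, by induction on $n$. We write $x=(x',t)$ and $\zeta=(\zeta',\zeta_n)$.

### Kernels supported in a cone

**Lemma 4.2.** *Let $n\ge2$. Let $P(\zeta')$ be homogeneous of even degree $a>0$ and positive on $\mathbb R^{n-1}\setminus0$. Let $Q(\zeta)$ be homogeneous of degree $b>0$, with coefficient $1$ on $\zeta_n^b$. Then there are distributions $G_1,G_2$ with*
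$$
P(\partial')G_1+Q(\partial)G_2=\delta_0.
$$
*They can be chosen homogeneous of degrees $a-n$ and $b-n$, smooth off $0$, and supported in a cone $\{|x'|\le\mu t\}$ for some $\mu>0$.*

*Proof.* Suppose first that $a<n-1$. Then $P(\partial')$ has a fundamental solution $F$ on $\mathbb R^{n-1}$ that is homogeneous of degree $a-n+1$ and real analytic off $0$. Consider the Cauchy problem
$$
Q(\partial)W=0,\qquad \partial_t^iW|_{t=0}=0\quad(i<b-1),\qquad \partial_t^{b-1}W|_{t=0}=F.
$$
Its power series solution is $W=\sum_{l\ge b-1}t^lc_l(\partial')F$, where $c_l$ is a homogeneous polynomial of degree $l-b+1$.

By Cauchy–Kovalevskaya, compactness of the unit sphere and homogeneity, the series defines an analytic function on $\{|t|<c|x'|\}$ for some $c>0$. This function is homogeneous of degree $a+b-n$. It satisfies $P(\partial')W=0$, term by term.

Take a smooth function $\chi$ equal to $1$ on $(-\infty,c/3]$ and to $0$ on $[2c/3,\infty)$. Put $W_+=1_{t>0}\,\chi(t/|x'|)W$, extended by zero. This is a locally integrable homogeneous function. Set
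$$
G_1=F\otimes\delta(t)-Q(\partial)W_+,\qquad G_2=P(\partial')W_+.
$$
The required identity and the homogeneities are immediate. Both distributions are smooth on $\{t>0\}$. Both vanish on $\{t<c|x'|/3\}$, by the equations and the Cauchy data of $W$. These two open sets cover $\mathbb R^n\setminus0$, so the lemma holds in this case.

In general, add enough extra variables $y$ to $x'$, with dual variables $\eta$, and apply the first case to $P(\zeta')+\sum\eta_i^a$ and $Q$. Then integrate the resulting distributions over $y$. This is legitimate because their supports lie in $\{|(x',y)|\le\mu t\}$, and it gives distributions on $\mathbb R^n$ with all the stated properties. ∎

### The tangential complex

For a symbol complex $E$, the maps $e_1,\dots,e_{n-1}$ make $E'=E/e_nE$ a symbol complex on $\mathbb R^{n-1}$. This is the usual tangential complex (compare [7]). Denote its operator by $D'$ and its cones by $\Sigma_j'$. Let $\pi(\zeta)=\zeta'$.

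**Lemma 4.3.** *If $(E,e_n)$ is exact in degrees $\ge p$, then $\Sigma'_j\subset\pi(\Sigma_{j+1})$ for all $j\ge p$.*

*Proof.* Let $\zeta'\notin\pi(\Sigma_{j+1})$ and $i\ge j$. Put $a=e(\zeta',0)$ and $b=e_n$, so that $ab=-ba$. By Lemma 2.2, the ideal $I_{i+1}$ has no zero on the line $\{(\zeta',\lambda):\lambda\in\mathbb C\}$. It therefore restricts to the unit ideal of $\mathbb C[\lambda]$. By (2.1), the complex $(E[\lambda],a+\lambda b)$ is exact in degree $i+1$.

Let $v\in E^i$ satisfy $av\in bE$. We must show that $v\in aE+bE$. Since $(a+\lambda b)bv=0$, we can write $bv=(a+\lambda b)u$ with $u\in E^i[\lambda]$.

The leading coefficient of $u$ is killed by $b$, so it equals $by$ for some $y$. If $u$ has degree $L\ge1$, subtracting $\lambda^{L-1}(a+\lambda b)y$ lowers its degree. We may therefore assume that $u=by$ is constant. Then $bv=aby=-bay$. So $b(v+ay)=0$, and $v+ay\in bE$. ∎

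### Sections vanishing on a double cone

**Proposition 4.4.** *Let $p\ge2$, and let $E$ be a symbol complex on $\mathbb R^n$ satisfying*
$$
\Sigma_p\cap\mathbb R^n\subset\{0\},\qquad \dim\Sigma_p\le p-1,\qquad \dim\Sigma_j\le n-j\quad(j\ge p). \tag{4.2}
$$
*Then there is a norm on $\mathbb R^n$ whose open unit ball $\Omega$ has the following property. Let $j\ge p$ and $k\ge1$. If $g\in C^{k,\alpha}_{\rm loc}(\mathbb R^n,E^j)$ satisfies $Dg=0$ and $g|_\Omega=0$, then $g=Dh$ for some $h\in C^{k+1,\alpha}_{\rm loc}(\mathbb R^n,E^{j-1})$ with $h|_\Omega=0$.*

*Proof.* We use induction on $n$. If $\Sigma_p=\emptyset$, then $E^j=0$ for $j\ge p$ and there is nothing to prove. This covers all $n<p$. So assume $\Sigma_p\ne\emptyset$, and hence $n\ge p\ge2$.

*Step 1: a good direction.* Adding the two bounds on $\dim\Sigma_p$ gives $2\dim\Sigma_p\le n-1$. The semialgebraic set $\{\operatorname{Im}\zeta:\zeta\in\Sigma_p\}$ therefore has real dimension less than $n$. Choose a real covector outside it, and choose linear coordinates in which this covector is $dt$.

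If $\zeta\in\Sigma_p$ and $\zeta'$ is real, then $\operatorname{Im}\zeta$ is a multiple of $dt$. Since $\Sigma_p$ is a cone, this multiple is zero. So $\zeta$ is real, and hence $\zeta=0$. Thus
$$
dt\notin\Sigma_p,\qquad \pi(\Sigma_p)\cap\mathbb R^{n-1}=\{0\}. \tag{4.3}
$$
In particular, $(E,e_n)$ is exact in degrees $\ge p$. By Lemma 4.3 and (4.3), the complex $E'$ satisfies (4.2) in dimension $n-1$. Let $|\cdot|'$ and $\Omega'$ be the norm and the ball given by induction.

*Step 2: solution operators in half-spaces.* By (4.3), some homogeneous polynomial $Q$ with $Q(dt)=1$ vanishes on $\Sigma_p$. Hence $\pi$ is finite on $\Sigma_p$, and $\pi(\Sigma_p)$ is an algebraic cone.

Write this cone as the zero set of homogeneous polynomials $P_i(\zeta')$ of a common positive degree. Put $P=\sum P_i\bar P_i$, where the bar conjugates coefficients. Then $P$ vanishes on $\Sigma_p$, and it is positive on $\mathbb R^{n-1}\setminus0$ by (4.3). By Lemma 2.2 and the Nullstellensatz, after replacing $P$ and $Q$ by powers we have $P,Q\in I_j$ for all $j\ge p$.

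For each such $j$, use (2.1) and Lemma 4.2 to define
$$
K_+=h_P(\partial)G_1+h_Q(\partial)G_2.
$$
This kernel is homogeneous of degree $1-n$ and smooth off $0$. Let $g_+\in C^{k,\alpha}_{\rm loc}(\mathbb R^n,E^j)$ be closed and supported in $\{t\ge0\}$. Addition is proper on the product of the two supports, so $K_+*g_+$ is defined, and it belongs to $C^{k+1,\alpha}_{\rm loc}$. By (2.1),
$$
D(K_+*g_+)=(P(\partial')G_1+Q(\partial)G_2)*g_+=g_+.
$$
Reversing $t$ gives a kernel $K_-$ for the lower half-space.

Choose $\mu>0$ such that $\operatorname{supp}K_\pm\subset\{|x'|'\le\pm\mu t\}$ in each of the finitely many degrees $j$. Define
$$
\Omega=\{(x',t):\ |x'|'+\mu|t|<1\}.
$$
If $x\in\Omega$, $y\in\operatorname{supp}K_\pm$ and $x-y\in\{\pm t\ge0\}$, then $x-y\in\Omega$ by the triangle inequality. Therefore $K_\pm*g_\pm$ vanishes on $\Omega$ whenever $g_\pm$ does.

*Step 3: extension from the hyperplane.* Fix $\psi\in C_c^\infty(\{|y|'<\mu\})$ with $\int\psi=1$. For a continuous function $a$ on $\mathbb R^{n-1}$, put
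$$
\mathcal E_\psi a(x',t)=\int a(x'+ty)\psi(y)\,dy.
$$
This function equals $a$ at $t=0$, and it vanishes on $\Omega$ if $a$ vanishes on $\Omega'$.

For $l\ge1$, a change of variables shows that each first derivative of $t^l\mathcal E_\psi a$ has the form $t^{l-1}\mathcal E_{\tilde\psi}a$ for another test function $\tilde\psi$. By induction on $l$, if $a\in C^{r,\alpha}_{\rm loc}$ then $t^l\mathcal E_\psi a\in C^{r+l,\alpha}_{\rm loc}$.

*Step 4: removing the jet of $g$ along $t=0$.* We modify $g$ finitely many times, each time subtracting $Dh$ for some $h\in C^{k+1,\alpha}_{\rm loc}$ with $h|_\Omega=0$.

The class of $g|_{t=0}$ in $E'$ is $D'$-closed and vanishes on $\Omega'$. By induction it equals $D'a$ for some $a\in C^{k+1,\alpha}_{\rm loc}$ vanishing on $\Omega'$. Lift $a$ linearly to $E^{j-1}$ and subtract $D\mathcal E_\psi a$. Now $e_ng|_{t=0}=0$.

Let $0\le l\le k$, and suppose that $\partial_t^ig|_{t=0}=0$ for all $i<l$. Then $e_n\partial_t^lg|_{t=0}=0$. For $l=0$ this was just arranged, and for $l\ge1$ it follows by applying $\partial_t^{l-1}$ to $Dg=0$.

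By exactness of $e_n$, we can write $\partial_t^lg|_{t=0}=e_nb$, where $b\in C^{k-l,\alpha}_{\rm loc}$ vanishes on $\Omega'$. Subtracting
$$D\Big(\frac{t^{l+1}}{(l+1)!}\,\mathcal E_\psi b\Big)$$
makes $\partial_t^ig|_{t=0}=0$ for all $i\le l$.

After the step $l=k$, the sections $g_\pm=1_{\pm t>0}\,g$ belong to $C^{k,\alpha}_{\rm loc}$, are closed, and vanish on $\Omega$. By Step 2, $h=K_+*g_++K_-*g_-$ solves the remaining problem. ∎

### Proof of Theorem 4.1

By Lemma 2.1, Proposition 4.4 applies with $p=q+1$. Let $\Omega$ be the resulting ball. We first prove:

$(*)$ *For $j\ge q$ and $k\ge2$, every closed $f\in C^{k,\alpha}(\overline\Omega,E^j)$ equals $Du$ for some $u\in C^{k+1,\alpha}(\overline\Omega,E^{j-1})$.*

Since $\Omega$ is convex, $f$ has an extension $\tilde f\in C^{k,\alpha}(\mathbb R^n)$. The section $D\tilde f$ is closed, has degree $j+1\ge p$, and vanishes on $\Omega$. By Proposition 4.4, $D\tilde f=Dh$ with $h\in C^{k,\alpha}_{\rm loc}$ vanishing on $\Omega$. So $f_1=\tilde f-h$ is a closed extension of $f$ to $\mathbb R^n$.

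Choose an inner product on each $E^j$. The operator $\Box=DD^*+D^*D$ is elliptic with constant coefficients. Solve $\Box w=f_1$ with $w\in C^{k+2,\alpha}$ on a Euclidean ball containing $\overline\Omega$. Then
$$f_2=f_1-DD^*w=D^*Dw$$
is killed by both $D$ and $D^*$, so it is smooth. By the Ehrenpreis–Malgrange–Palamodov theorem, $f_2=Du_2$ with $u_2$ smooth on that ball. Taking $u=D^*w+u_2$ proves $(*)$.

By the open mapping theorem, we can choose $u$ in $(*)$ with $\|u\|_{k+1}\le C\|f\|_k$.

Now let $f\in C^{3,\alpha}(\overline\Omega,E^j)$ be arbitrary. Apply $(*)$ to $Df$ to find $h$ with $Dh=Df$ and $\|h\|_3\le C\|Df\|_2$. Apply it again to write $f-h=Dv$ with $\|v\|_4\le C\|f\|_3$. This is (4.1). ∎

## 5. Proof of Theorem A(1)

Fix a point, and choose coordinates centred at it. In local trivializations the Spencer operator is $\mathsf D=\sum e_i(x)\partial_i+e_0(x)$. By Lemma 2.3, Theorem 4.1 applies to the frozen operator $D=\sum e_i(0)\partial_i$.

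Dilation by a factor $r>0$ transforms $\mathsf D$, up to a constant factor, into
$$
\mathsf D_r=\sum e_i(rx)\partial_i+re_0(rx).
$$
We have $\mathsf D_r^2=0$, and $\|(\mathsf D_r-D)u\|_k\le Cr\|u\|_{k+1}$ for $k=2,3$.

Let $f\in C^{3,\alpha}(\overline\Omega)$ have degree $q$ and satisfy $\mathsf D_rf=0$. Then $\|Df\|_2\le Cr\|f\|_3$. By (4.1) there is $v$ with
$$
\|v\|_4\le C\|f\|_3,\qquad\|f-\mathsf D_rv\|_3\le C'r\|f\|_3.
$$
The remainder $f-\mathsf D_rv$ is again $\mathsf D_r$-closed. If $C'r\le1/2$, we can iterate and sum the resulting series. This gives $u\in C^{4,\alpha}(\overline\Omega)$ with $\mathsf D_ru=f$.

Undoing the dilation, every smooth closed germ $f$ of degree $q$ equals $\mathsf Du$ for some germ $u\in C^{4,\alpha}$.

It remains to find a smooth primitive. Solve the determined elliptic equation $(\mathsf D\mathsf D^*+\mathsf D^*\mathsf D)w=u$ near $0$, and put $u'=\mathsf D^*\mathsf Dw$. Then $\mathsf Du'=f$ and $\mathsf D^*u'=0$. By elliptic regularity, $u'$ is smooth. ∎

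## 6. Nonlinear systems

**Proposition 6.1.** *Let $\mathcal R$ be a smooth involutive first order system, not necessarily elliptic, and let $y_0\in\mathcal R$. Suppose that (4.1) holds in degree $1$ for $C(\mathfrak g_{y_0})$ on some bounded convex open set $\Omega\ni0$. Then $y_0$ is the 1-jet of a local solution of class $C^{4,\alpha}$.*

*Proof.* After translating and subtracting an affine function, we may assume $y_0=(0,0,0)$. Put $E=C(\mathfrak g_{y_0})$, so that $E^0=V$ and $E^1=(T^*\otimes V)/\mathfrak g_{y_0}$. Near $y_0$, write $\mathcal R=\{\Phi=0\}$, where $\Phi(x,u,p)\in E^1$ and $\Phi_p(0)$ is the quotient map.

*A compatibility identity.* For $f=\Phi(j^1u)$, the chain rule has the form
$$
\nabla f=\tau(j^1u)+\sigma(j^1u)\nabla^2u,\qquad \sigma(y):S^2T^*\otimes V\to T^*\otimes E^1.
$$
For $y\in\mathcal R$, the kernel of $\sigma(y)$ is the first prolongation of $\mathfrak g_y$. So $\sigma$ has constant rank on $\mathcal R$. By the tangency condition in the definition of involutivity, $\tau(y)\in\operatorname{im}\sigma(y)$ for $y\in\mathcal R$.

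Write $Df=\beta_0\nabla f$ for $E^1$-valued $f$. Since $D^2=0$, we have $\beta_0\sigma(0)=0$. For $y\in\mathcal R$, let $\Pi_y$ be the orthogonal projection onto $\operatorname{im}\sigma(y)$ and put $\beta(y)=\beta_0(1-\Pi_y)$. Extend $\beta$ smoothly off $\mathcal R$.

Then $\beta(0)=\beta_0$, and both $\beta\tau$ and $\beta\sigma$ vanish on $\{\Phi=0\}$. By Hadamard's lemma there are smooth maps $\gamma_0,\gamma_1$ such that
$$
\beta(j^1u)\nabla f=\big(\gamma_0(j^1u)+\gamma_1(j^1u)\nabla^2u\big)f \tag{6.1}
$$
for every $u$ whose 1-jet is near $y_0$.

*The iteration.* Put $u(x)=r\,w(x/r)$ and $\Phi_r(w)=\Phi(rx,rw,\nabla w)$. Let $\mathcal W$ be the space of $w\in C^{4,\alpha}(\overline\Omega,V)$ with zero 1-jet at $0$. For small $\epsilon$, and for $r,\|w\|_4,\|w-v\|_4\le2\epsilon$, we have
$$
\|\Phi_r(0)\|_3\le Cr,\qquad
\|\Phi_r(w-v)-\Phi_r(w)+Dv\|_3\le C\epsilon\|v\|_4. \tag{6.2}
$$
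Here and below, the constants do not depend on $r$ or $\epsilon$.

Let $w\in\mathcal W$ with $\|w\|_4\le\epsilon$, and put $f=\Phi_r(w)$. After rescaling, (6.1) reads $\beta\nabla f=(r\gamma_0+\gamma_1\nabla^2w)f$, with coefficients evaluated at $(rx,rw,\nabla w)$. Hence $\|Df\|_2\le C\epsilon\|f\|_3$. By (4.1) there is $v$ with
$$
\|v\|_4\le C\|f\|_3,\qquad\|f-Dv\|_3\le C\epsilon\|f\|_3. \tag{6.3}
$$

Since $f(0)=0$, we get $|Dv(0)|\le C\epsilon\|f\|_3$. Subtracting from $v$ its first order Taylor polynomial changes $Dv$ by the constant $Dv(0)$. So we may take $v\in\mathcal W$ in (6.3). Provided $\|v\|_4\le\epsilon$, (6.2) now gives
$$
\|\Phi_r(w-v)\|_3\le C'\epsilon\,\|\Phi_r(w)\|_3.
$$

Fix $\epsilon$ with $C'\epsilon\le1/2$, and iterate from $w=0$. The corrections have norms at most $C''r\,2^{-m}$, for $m=0,1,\dots$. If $r$ is small enough, their sum is at most $\epsilon$, so every step is legitimate. The iterates converge in $\mathcal W$ to a zero of $\Phi_r$. ∎

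We also use the following standard regularity fact. *A $C^{2,\alpha}$ solution of a smooth system $\Phi(j^1u)=0$ is smooth, provided the symbol $s(\xi)=\sum\xi_i\Phi_{p_i}$ along the solution is injective for all real $\xi\ne0$.*

Indeed, $\sum_i\Phi_{p_i}^{\mathsf t}\,\partial_i[\Phi(j^1u)]=0$ is a determined quasilinear system of second order with symbol $s(\xi)^{\mathsf t}s(\xi)>0$. Its coefficients depend only on $j^1u$, so the Schauder bootstrap applies.

### Proof of Theorem B

Suppose $n\le3$ or $\kappa\le1$. Then (2.2) holds with $q=1$. Theorem 4.1 and Proposition 6.1 give a solution with the prescribed 1-jet. It is smooth by the regularity fact above.

Now let $n\ge4$ and $2\le\kappa<n$. Take the system $R$ and the function $f$ of §3, with $q=1$. Replace the equation $L_1u=0$ by $L_1u=f$, and keep the other equations. We have shown that this system has no solution near $0$.

Let $R_l^f$ be the set of $l$-jets satisfying the prolonged inhomogeneous equations. The right-hand side is closed in a formally exact complex, so $R_l^f$ is a smooth affine bundle over $\mathbb R^n$ modelled on $R_l$. The maps $R^f_{l+1}\to R^f_l$ are onto, because their linear parts are.

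For large $l$, the usual reduction to first order,
$$
\mathcal R=R^f_{l+1}\subset J^1(R^f_l),
$$
is therefore an involutive system. Its tableaux are the spaces $\ker(R_{l+1}\to R_l)_x$, which are elliptic with characteristic cones of dimension $\kappa$. Its solutions are the $l$-jets of solutions of the inhomogeneous system. So no point of $\mathcal R$ over $x=0$ is the 1-jet of a solution. ∎

### Proof of Theorem C

*An involutive system.* Regard (1.2) as a first order system $\mathcal R$ on $\mathbb R^n$ for the pair $(\theta,a)$. If $X_1,\dots,X_n$ is the frame dual to $\theta$, the second equation says that $(a,X_1a,\dots,X_na)\in N$. Up to a linear change of coordinates, the tableau of $\mathcal R$ is
$$(S^2T^*\otimes\mathbb R^n)\oplus\mathfrak g,$$
where $\mathfrak g$ is the tableau of $N$. By (C3) it is involutive, and its prolongation has constant dimension.

We check the tangency condition. A point of $\mathcal R$ determines the 1-jets of the forms $\varpi^i=-\frac12c^i_{jk}(a)\theta^j\wedge\theta^k$. Condition (C1) says that $d\varpi^i=0$ at that point. By the polynomial Poincaré lemma, we can choose the second derivatives of $\theta$ so that $d\theta^i-\varpi^i$ has zero 1-jet.

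At the same point, $X_iX_ja-X_jX_ia=c_{ij}^kF_k$, while the symmetric part of $X_iX_ja$ can be prescribed freely. So we can arrange $X_iX_ja=F_{ij}$, with $F_{ij}$ as in (C2). Thus $\mathcal R$ is involutive.

*Existence.* Assume $n\le3$ or $\kappa\le1$. Given a point of $N$, choose $y_0\in\mathcal R$ above it with $\theta^i=dx_i$. Then
$$
C^j(\mathfrak g_{y_0})=(\Lambda^{j+1}T^*\otimes\mathbb R^n)\oplus C^j(\mathfrak g),
$$
and $D$ is the exterior derivative on the first summand.

Apply Theorem 4.1, with $q=1$, to the elliptic complex $(\Lambda^\bullet T^*\otimes\mathbb R^n)\oplus C^\bullet(\mathfrak g)$. On a single domain $\Omega$, we obtain (4.1) for the first summand in degree $2$ and for the second in degree $1$. Together these give (4.1) for $C(\mathfrak g_{y_0})$ in degree $1$. Proposition 6.1 now yields a solution $(\theta,a)$ of class $C^{4,\alpha}$ through the given point.

*Regularity.* Pass to harmonic coordinates $x^\mu$ for the metric $\sum(\theta^i)^2$. They are of class $C^{5,\alpha}$ [3], so the functions $X_i^\mu=X_ix^\mu$ and $a$ are still of class $C^{4,\alpha}$. The structure equations and harmonicity give
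$$
X_iX_j^\mu-X_jX_i^\mu=c_{ij}^k(a)X_k^\mu,\qquad
\sum_iX_iX_i^\mu=-\sum_{i,j}c^j_{ji}(a)X_i^\mu.
$$
Together with the equation for $a$, these form a smooth first order system for $(X_i^\mu,a)$.

Its symbol is block diagonal. The block for $a$ is injective because $\mathfrak g$ is elliptic. The other block is injective because $\xi_i\dot X_j=\xi_j\dot X_i$ and $\sum\xi_i\dot X_i=0$ imply $|\xi|^2\dot X_j=0$. So the realization is smooth in these coordinates.

*Failure.* For $n\ge4$ and $2\le\kappa<n$, let $\mathcal R\subset J^1(\mathbb R^n,V)$ be the counterexample in Theorem B, written in a trivialization of $R_l^f$. Put
$$X=\mathbb R^n\times V,\qquad c=0,\qquad N=\{((x,u),(\mathrm{id},p)):(x,u,p)\in\mathcal R\}.$$
Condition (C1) is trivial, and (C2) and (C3) express the involutivity of $\mathcal R$. The characteristic cones are those of $\mathcal R$.

In any realization we have $dx=\theta$. So $x$ is a local coordinate system, and $u(x)$ solves $\mathcal R$. Hence no realization passes through a point with $x=0$. ∎
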